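# Hodge index theorems for hyperkähler curvature, and bounds on Betti and Chern numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible hyperkähler manifold or orbifold of complex dimension $2n\ge4$ satisfies $b_2\le 6n+11$. We prove, in quantitative form, the conjecture of Sawon and of Beckmann–Song that the Fujiki constant of $\mathrm{ch}_4$ is positive. We also show that every Chern number of a compact hyperkähler manifold is at most $324^n n!$ in absolute value, which is optimal up to the base of the exponential. The proofs use Hodge index theorems on the holonomy bundle, and do not use Lagrangian fibrations.

## 1. Introduction

An *irreducible hyperkähler manifold* (or *orbifold*) is a compact connected Riemannian manifold (or effective orbifold) $X$ of real dimension $4n$ with holonomy group $Sp(n)$. We fix a parallel complex structure, with Kähler form $\omega$ and holomorphic symplectic form $\sigma$.

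Cappelletti Montano, De Nicola and Yudin [CDY] asked how strongly a parallel quaternionic structure restricts topology. They obtained lower bounds for the Betti numbers of 3-cosymplectic manifolds. Upper bounds reduce to a central problem of hyperkähler geometry: to bound the topology of $X$ in terms of $n$.

### Previous results

* The sharp bound $b_2\le23$ is due to Guan [Gu] for $n=2$ and to Fu–Wang–Wang–Zheng [FWWZ] for $n=3$. Fu and Menet [FM] extended Guan's bound to orbifolds.
* The recent proofs of the hyperkähler SYZ conjecture [OA, EM], combined with [EFGMS], give finitely many deformation types with $b_2\ge5$ in each dimension. They give no explicit bounds.
* The best explicit bound in general dimension is $b_2\le 8n+13$ for $n\ge5$, due to Fu–Wang–Zheng [FWZ]. It uses SYZ, and it is stated conditionally on a proposition from a preprint on bases of Lagrangian fibrations. That paper also announces $b_2\le24$ for $n=4$.
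* Kim and Laza [KL] derived stronger bounds from a conjecture on the Looijenga–Lunts–Verbitsky decomposition.
* Sawon [Sa] and Beckmann–Song [BS] bounded $b_2$ assuming that the Fujiki constant of $\mathrm{ch}_4$ is positive. They conjectured this positivity, which was known for $n=2$ and in the known examples.

### New results

**Theorem A.** *Every irreducible hyperkähler manifold or orbifold with $n\geq2$ satisfies*
$$b_2(X)\le 6n+11 .$$

This is unconditional, and it is sharp for $n=2$. For manifolds it improves the best previous bound for every $n\ge5$. For orbifolds with $n>2$ we know of no previous general bound.

For a characteristic class $\gamma$ of degree $4k$ on a manifold $X$, the Fujiki constant $C(\gamma)$ is defined by $\int\gamma\,\alpha^{2n-2k}=C(\gamma)q(\alpha)^{n-k}$, where $q$ is the Beauville–Bogomolov form. Define $\nu(X)$ by
$$C(\mathrm{ch}_4)=\frac{5(2n-1)}{12(2n-3)}\,\frac{C(c_2)^2}{C(1)}\;\nu(X).\tag{1.1}$$
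In terms of Rozansky–Witten invariants, $\nu=-b_{\Theta^{n-2}\Theta_2}/b_{\Theta^n}$; see [Sa, §6].

**Theorem B.** *Every irreducible hyperkähler manifold with $n\ge2$ satisfies*
$$\nu(X)\ \ge\ \frac{n+1}{(2n+1)(4n+7)} .$$
*In particular $C(\mathrm{ch}_4)>0$ and $b_{\Theta^{n-2}\Theta_2}<0$.*

This proves the positivity predicted in [BS], which is the case $k=2$ of [Sa, Conjecture 1]. For $K3^{[n]}$ one has $\nu=(n+1)/(3(n+3)^2)$. So the inequality is an equality for $K3^{[2]}$, and it has the correct order of magnitude in $n$.

**Theorem C.** *Let $X$ be a compact connected hyperkähler manifold of complex dimension $2n$, not necessarily irreducible. Every Chern number of $X$ has absolute value at most $324^n\,n!$.*

The product of $n$ K3 surfaces has $c_2^n=24^n n!$, so only the constant $324$ can be improved. Theorem C bounds the Euler characteristic explicitly. It also shows that hyperkähler manifolds represent finitely many complex cobordism classes in each dimension, with no assumption on $b_2$.

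**Corollary D.** *Let $M^{4n+3}$ be a compact connected 3-cosymplectic manifold with $n\ge2$. Then $b_2(M)\le\binom{4n+3}{2}$, and the torus attains this bound. If the holonomy algebra is $\mathfrak{sp}(n)$, then $b_2(M)\le6n+14$ and the second basic Betti number is at most $6n+11$.*

### Method

The square of the curvature is a closed $(0,2)$-form with values in a tensor bundle. Its trace represents $c_2$. Its trace-free part is invisible in $H^*(X)$, but the Jacobi identity of Rozansky–Witten and Kapranov [RW, Ka] expresses its self-intersection through Chern classes. We apply a Hodge index theorem to this part.

The main new tool is Theorem 4.2. It is a Hodge index theorem in which 4-forms are evaluated on a frame of creation and annihilation operators.

In Sections 2–5, $X$ may be an orbifold, except where Fujiki constants appear.

## 2. Calculus on the holonomy bundle

Let $V=\mathbb C^{2n}$, with Hermitian product $\langle\,,\rangle$ (linear in the first variable), antilinear quaternionic structure $J$, and symplectic form $\varepsilon$. These are related by $\langle x,y\rangle=\varepsilon(x,Jy)$. Put $K=Sp(n)$.

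Choose an orthonormal basis $e_1,\dots,e_{2n}$ with $e_{n+i}=Je_i$. The tensor $\sum_a e_a\otimes Je_a$ is skew and independent of the orthonormal basis. An index $a$ on a tensor means that $e_a$ is inserted, and $\bar a$ means that $Je_a$ is inserted.

Let $P\to X$ be the principal $K$-bundle of unitary symplectic frames $V\cong T^{1,0}X$. It is a compact manifold, even when $X$ is an orbifold. Any two of its points are joined by a horizontal path.

Let $\nabla_a$ be the horizontal complex vector field corresponding to $e_a$, and let $\bar\nabla_a$ be its conjugate. These fields are divergence-free for the natural probability measure on $P$.

The curvature is described by an equivariant function $R:P\to \mathrm{Sym}^4V^*$ satisfying $R(Jx,Jy,Jz,Jt)=\overline{R(x,y,z,t)}$; see [RW, HS]. Define $\Phi(x,y,z)\in V$ by
$$\varepsilon(\Phi(x,y,z),t)=R(x,y,z,t).$$
The curvature has type $(1,1)$, and its value on $(\bar y,x)$ is a fixed nonzero multiple of $\Phi(Jy,x,\cdot)\in\mathfrak{sp}(V)$. Thus the $\nabla_a$ commute with each other, and so do the $\bar\nabla_a$. The bracket $[\bar\nabla_a,\nabla_b]$ is a fixed nonzero multiple of the vertical field of $\Phi(Je_a,e_b,\cdot)$.

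The symmetry of $R$ gives
$$\sum_a[\bar\nabla_a,\nabla_a]=0,\qquad \sum_{a,b}e_a\wedge Je_b\,[\bar\nabla_a,\nabla_b]=0,\qquad \sum_a e_a\wedge\Phi(Je_a,x,y)=0.\tag{2.1}$$

By a *$k$-form* we now mean a smooth function $P\to\bigwedge^kV$. Let $\tau$ be the antilinear algebra automorphism induced by $J$, and put
$$D=\sum_a e_a\wedge\bar\nabla_a,\qquad D'=\sum_a Je_a\wedge\nabla_a,\qquad u=\sum_{i=1}^n e_i\wedge Je_i .$$
The definitions and (2.1) give
$$D^2=D'^2=DD'+D'D=0,\qquad \tau D=D'\tau,\qquad \tau D'=-D\tau.\tag{2.2}$$
This is the quaternionic Dolbeault complex [Ve], lifted to $P$.

The metric identifies equivariant forms with values in a representation of $K$ with $(0,k)$-forms on $X$ with values in the associated bundle. Under this identification $D=\bar\partial$, and $u$ is a constant multiple of $\bar\sigma$.

*Closed* means $D$-closed, and $\equiv$ denotes equality modulo $D$-exact forms. For a $2k$-form $\gamma$ put
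$$m(\gamma)=\int_P\frac{\gamma\, u^{n-k}}{u^n}.$$
Every coefficient of an exact form has mean zero, so $m$ vanishes on exact forms. Since $H^{0,2}(X)=\mathbb C\bar\sigma$,
$$\gamma\equiv m(\gamma)\,u\quad\text{for every closed 2-form }\gamma\text{ pulled back from }X.\tag{2.3}$$

A tensor-valued form $T$ is *real* if $\tau T(x_1,\dots,x_k)=T(Jx_1,\dots,Jx_k)$. A closed real form is also $D'$-closed. The 1-form $\Phi$ is real, and it is closed by the Bianchi identity. We write
$$(T,T')=\sum T_{a_1\dots a_k}\wedge T'_{\bar a_1\dots\bar a_k}.$$

The next lemma expresses the naturality of the Atiyah class [Ka].

**Lemma 2.1.** *If $T$ is a closed equivariant 1-form with $k$ tensor slots, then*
$$\sum_{i=1}^k\sum_r\Phi(x,y_i,e_r)\wedge T(y_1,\dots,Je_r,\dots,y_k)\equiv0,$$
*where $Je_r$ is in the $i$-th slot.*

*Proof.* It suffices to take $x=e_b$. Since $DT=0$, we have $D\nabla_bT=\sum_a e_a\wedge[\bar\nabla_a,\nabla_b]T$. The commutator acts through $\Phi(Je_a,e_b,\cdot)$ on the form index and on the tensor slots of $T$. The contribution of the form index vanishes by the last identity in (2.1). By the symmetry of $R$, the tensor slots contribute a nonzero constant times the stated sum. ∎

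## 3. A scalar Hodge index theorem

Call a real element of $\bigwedge^2V$ *semipositive* if it is a sum of elements $v\wedge Jv$. Call it *positive* if it remains semipositive after subtracting a small positive multiple of $u$. A product of $n$ semipositive elements is a nonnegative multiple of $u^n$; see [AV].

By the quaternionic spectral theorem, every real $\alpha$ is $K$-conjugate to some $\sum g_ie_i\wedge Je_i$ with $g_i\in\mathbb R$. Hence $\alpha\mapsto\alpha^n/u^n$ is a hyperbolic polynomial whose cone consists of the positive elements. Gårding's inequality [Ga] then says that, for $\Psi$ a product of $n-2$ positive elements and $\alpha$ real,
$$\alpha\, u\,\Psi=0\quad\Longrightarrow\quad \alpha^2\Psi/u^n\le0.\tag{3.1}$$

The forms in this section need not be equivariant.

**Proposition 3.1.** *Let $n\ge2$, and let $\Psi$ be a product of $n-2$ closed positive 2-forms. If $\alpha$ is a closed real 2-form with $m(\alpha\Psi)=0$, then $m(\alpha^2\Psi)\le0$.*

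*Proof.* For a real function $f$, the form $D'Df$ is real and exact by (2.2). Put $\mathcal Lf=D'Df\wedge u\Psi/u^n$. For real $f,g$, integration by parts gives
$$\int_P g\,\mathcal Lf=\int_P\frac{Df\wedge\tau Dg\wedge u\Psi}{u^n}.$$
The Hermitian form $(v,w)\mapsto v\wedge Jw\wedge u\Psi/u^n$ is positive definite. Taking real parts, we obtain $\mathcal L=\sum Y_i^*Y_i$ for real vector fields $Y_i$ that span the horizontal distribution.

This distribution is real analytic, because the metric is Einstein, and it connects any two points of $P$. By Nagano's theorem [Na] it is bracket generating. By Hörmander's theorem and subelliptic estimate [Hö], $\mathcal L$ is hypoelliptic with compact resolvent. Its kernel consists of the constants, so its range contains every smooth function of mean zero.

We can therefore choose $f$ with $(\alpha+D'Df)u\Psi=0$. Apply (3.1) to $\alpha+D'Df$ and integrate. ∎

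The usual proof of the Khovanskii–Teissier inequalities now applies.

**Corollary 3.2.** *If $\Omega$ is a closed semipositive 2-form, then $m(\Omega^n)\le m(\Omega)^n$.*

*Proof.* By continuity we may assume that $\Omega$ is positive. Put $m_k=m(\Omega^k)$. For $1\le k<n$, apply Proposition 3.1 to
$$\Psi=\Omega^{k-1}u^{n-k-1},\qquad \alpha=\Omega-(m_k/m_{k-1})u.$$
This gives $m_{k+1}m_{k-1}\le m_k^2$. Since $m_0=1$, it follows that $m_n\le m_1^n$. ∎

## 4. An operator-valued Hodge index theorem

Let $\mathcal F$ be the space of polynomials in $(x,y)\in V\oplus V$. Give it the Fischer inner product, for which $\|1\|=1$ and the directional derivative $\partial^x_v$ is adjoint to multiplication by $\langle x,v\rangle$, and likewise for $y$.

For $v\in V$ define four operators on $\mathcal F$:
$$Z_1(v)=\varepsilon(x,v),\quad Z_2(v)=\varepsilon(y,v),\quad Z_3(v)=\partial^x_v,\quad Z_4(v)=\partial^y_v .$$
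They satisfy
$$[Z_i(v),Z_j(w)]=\eta_{ij}\,\varepsilon(v,w),$$
where $\eta_{ij}=1$ if $|i-j|=2$ and $\eta_{ij}=0$ otherwise. Their adjoints are given by
$$Z_i(Jv)=Z_{i+2}(v)^*,\qquad Z_{i+2}(Jv)=-Z_i(v)^*\qquad(i=1,2).\tag{4.1}$$

For fixed $v$ the four operators $Z_i(v)$ commute. Hence the following expressions vanish when two adjacent vectors coincide, and they define linear maps on $\bigwedge^2V$ and $\bigwedge^4V$:
$$Z_{ij}(v\wedge w)=Z_i(v)Z_j(w)-Z_j(v)Z_i(w),$$
$$\Delta(v_1\wedge\dots\wedge v_4)=\sum_{\rho\in S_4}\mathrm{sgn}(\rho)\,Z_{\rho(1)}(v_1)\cdots Z_{\rho(4)}(v_4).$$

By (4.1), $Z_{ij}(\tau\beta)=Z_{kl}(\beta)^*$, where the correspondence $ij\mapsto kl$ exchanges $12$ with $34$, exchanges $14$ with $23$, and fixes $13$ and $24$. The Laplace expansion of $\Delta$ therefore reads
$$\Delta(\tau\beta\wedge\alpha)=\sum_{ij\in\{12,34,14,23\}}Z_{ij}(\beta)^*Z_{ij}(\alpha)-Z_{13}(\beta)^*Z_{24}(\alpha)-Z_{24}(\beta)^*Z_{13}(\alpha).\tag{4.2}$$

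For $\alpha=\sum_k\alpha_k\otimes f_k\in\bigwedge^2V\otimes\mathcal F$, define
$$Q(\alpha)=\sum_{k,l}\big\langle\Delta(\tau\alpha_l\wedge\alpha_k)f_k,f_l\big\rangle,\qquad \varphi(\alpha)=\sum_k(Z_{13}+Z_{24})(\alpha_k)f_k .$$

**Lemma 4.1.** *If $\varphi(\alpha)=0$, then $Q(\alpha)\ge0$.*

*Proof.* Put $z_{ij}=\sum_kZ_{ij}(\alpha_k)f_k$. By (4.2),
$$Q(\alpha)=\|z_{12}\|^2+\|z_{34}\|^2+\|z_{14}\|^2+\|z_{23}\|^2-2\,\mathrm{Re}\langle z_{13},z_{24}\rangle .$$
The hypothesis says that $z_{24}=-z_{13}$. ∎

Let $L$ be multiplication by $\varepsilon(x,y)$, and let $\Lambda=L^*=\sum\varepsilon_{ab}\partial_{x_a}\partial_{y_b}$. Then $[\Lambda,L]=2n+\deg$. The only nonzero commutators of $L$ and $\Lambda$ with the $Z_i$ are
$$[L,Z_3]=Z_2,\quad [L,Z_4]=-Z_1,\quad [\Lambda,Z_1]=Z_4,\quad[\Lambda,Z_2]=-Z_3 .\tag{4.3}$$
It follows that $L$ and $\Lambda$ commute with every $\Delta(\gamma)$. Indeed, each commutator is a sum of alternating expressions in which one family $Z_i$ occurs twice.

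Let $U\subset\mathcal F$ be the space of polynomials of bidegree $(2,2)$ in $(x,y)$. The map $\varphi$ sends $\bigwedge^2V\otimes U$ to $U$. The $K$-invariants of $U$ are spanned by $\varepsilon(x,y)^2$.

**Theorem 4.2.** *Let $\alpha$ be an equivariant $U$-valued 2-form with $D\alpha=D'\alpha=0$ and $\Lambda\alpha=0$. Then $\int_PQ(\alpha)\ge0$.*

*Proof.* We shall solve $\varphi(\alpha+D'Df)=0$ for an equivariant function $f:P\to U$.

*Ellipticity.* By (4.1),
$$(Z_{13}+Z_{24})(Jw\wedge v)=\sum_{i=1}^4Z_i(w)^*Z_i(v).$$
Hence
$$\varphi(D'Df)=-\sum_{i=1}^4T_i^*T_if,\qquad T_i=\sum_aZ_i(e_a)\bar\nabla_a .\tag{4.4}$$
At a nonzero real covector of $X$, the symbol of $T_1$ is multiplication by a nonzero linear form in $x$. This is injective. So (4.4) is a self-adjoint elliptic operator on $X$.

*The kernel.* Suppose $f$ lies in its kernel. Then $T_1f=0$. The operator
$$Y_v=[\partial^x_v,T_1]=\sum_a\varepsilon(v,e_a)\bar\nabla_a$$
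commutes with $\partial_v^x$ and with $T_1$. Since $f$ is quadratic in $x$,
$$0=T_1^3(\partial_v^x)^3f=-6\,Y_v^3f .$$
By polarization, all third-order $\bar\nabla$-derivatives of $f$ vanish.

The first identity in (2.1) gives $\sum\|\nabla_ag\|_{L^2}^2=\sum\|\bar\nabla_ag\|_{L^2}^2$ for every function $g$ on $P$. So a function killed by all $\bar\nabla_a$ is constant along horizontal paths, and hence constant. If it is itself a $\bar\nabla$-derivative, it has mean zero and therefore vanishes.

Applying this to the second derivatives of $f$, then to the first derivatives, and then to $f$, shows that $f$ is constant. By equivariance, $f$ is a multiple of $\varepsilon(x,y)^2$.

*Solvability.* By (4.3), $[\Lambda,Z_{13}+Z_{24}]=-2Z_{34}$, which commutes with $\Lambda$. Thus $\Lambda\alpha=0$ implies $\Lambda^2\varphi(\alpha)=0$. In other words, $\varphi(\alpha)$ is orthogonal to $\varepsilon(x,y)^2$. The required $f$ exists by the Fredholm alternative.

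*Conclusion.* Put $\tilde\alpha=\alpha+D'Df$. Lemma 4.1 gives $Q(\tilde\alpha)\ge0$ everywhere.

Expand in a fixed basis of $U$. By (2.2), the forms $\alpha_k$ and $\tau\alpha_l$ are closed, and $\tilde\alpha_k\equiv\alpha_k$ and $\tau\tilde\alpha_l\equiv\tau\alpha_l$. So $\tau\tilde\alpha_l\wedge\tilde\alpha_k-\tau\alpha_l\wedge\alpha_k$ is exact, and all its coefficients have mean zero. Therefore $\int_PQ(\alpha)=\int_PQ(\tilde\alpha)\ge0$. ∎

## 5. Proofs of Theorems A and B

Assume $n\ge2$. Define the closed real 2-forms
$$h_{abcd}=\sum_r\Phi_{abr}\Phi_{cd\bar r},\qquad B_{ab}=\sum_{c,r}\Phi_{acr}\Phi_{b\bar c\bar r},\qquad \Theta=\sum_aB_{a\bar a}.$$
The tensor $B$ is skew. The tensor $h$ is symmetric in each pair of indices and under exchange of the pairs. Reordering the four odd factors gives
$$(h,h)=-(B,B).\tag{5.1}$$

The form $\Theta=\sum\Phi_{abc}\wedge\tau\Phi_{abc}$ is semipositive and nonzero. By (2.3), $\Theta\equiv\lambda u$ with $\lambda>0$. Put
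$$\nu=m\big((B,B)\big)/\lambda^2 .$$
In §5.3 we check that this agrees with (1.1).

### 5.1. The lower bound for $\nu$

Let $h^0$ be $h$ minus its total symmetrization. Lemma 2.1 with $T=\Phi$ gives $h(x,x,x,x)\equiv0$, so $h^0\equiv h$. Define the $U$-valued 2-form
$$H(x,y)=h^0(x,x,y,y).$$
Since $h^0(x,x,x,y)=0$, the polynomial $H$ is invariant under $SL_2$ acting on the pair $(x,y)$. Also $\Lambda H=4B(x,y)$ and $\Lambda^2H=4\Theta$.

For $\alpha=\sum\alpha_k\otimes f_k$, define the 4-form $N(\alpha)=\sum_{k,l}\langle f_k,f_l\rangle\,\alpha_k\wedge\tau\alpha_l$. By reality and (5.1),
$$N(H)=4(h^0,h^0)\equiv-4(B,B),\qquad N(\Lambda H)=16(B,B),\qquad N(\Lambda^2H)=16\,\Theta^2.\tag{5.2}$$

From $[\Lambda,L]=2n+\deg$, the orthogonal projection of $U$ onto $\ker\Lambda$ is
$$\pi=1-\frac{L\Lambda}{2n+2}+\frac{L^2\Lambda^2}{2(2n+1)(2n+2)} .\tag{5.3}$$
It commutes with every $\Delta(\gamma)$. For $\gamma\in\bigwedge^4V$ put $\kappa(\gamma)=n(n-1)\,\gamma u^{n-2}/u^n$.

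**Lemma 5.1.** *At every point,*
$$Q(\pi H)=-\kappa\Big(12\,N(H)-\frac{n+4}{n+1}\,N(\Lambda H)+\frac{1}{2n+1}\,N(\Lambda^2H)\Big).$$

*Proof.* Let $E=\mathrm{span}(e_1,e_2,Je_1,Je_2)$. We regard $E^*$ as a subspace of $V^*$ by orthogonal projection.

*Reduction to $R\in\mathrm{Sym}^4E^*$.* The difference of the two sides is a $K$-invariant homogeneous quartic polynomial in the real tensor $R$. It extends to an $Sp(V)$-invariant complex quartic $F$ on $\mathrm{Sym}^4V^*$.

Suppose $F$ vanishes on the real elements of $\mathrm{Sym}^4E^*$. Then it vanishes on $\mathrm{Sym}^4E^*$ and on all its $Sp(V)$-translates. Four generic linear forms $l_1,\dots,l_4$ span a translate of $E^*$. So the polarization of $F$ vanishes on $(l_1^4,\dots,l_4^4)$. Fourth powers span $\mathrm{Sym}^4V^*$, and hence $F=0$.

*Reduction to three vectors.* Now let $R\in\mathrm{Sym}^4E^*$. Then $H\in\bigwedge^2E\otimes U_E$, where $U_E$ consists of the $SL_2$-invariant polynomials of bidegree $(2,2)$ on $E\oplus E$.

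The line $\bigwedge^4E$ is spanned by $\mathrm{vol}=e_1\wedge Je_1\wedge e_2\wedge Je_2$, and $\kappa(\mathrm{vol})=1$. So it suffices to show that, for $f,g\in U_E$,
$$-\langle\Delta(\mathrm{vol})\pi f,\pi g\rangle=12\langle f,g\rangle-\frac{n+4}{n+1}\langle\Lambda f,\Lambda g\rangle+\frac{\langle\Lambda^2f,\Lambda^2g\rangle}{2n+1}.\tag{5.4}$$

Put $\beta=e_1\wedge e_2$. Let $\delta=Z_{12}(\beta)1$, which is a $2\times2$ determinant in orthonormal coordinates. Let $L_E$ be the analogue of $L$ for $E$.

Under $Sp(2)$, the 20-dimensional Schur module $U_E$ is the sum of three irreducible modules, of dimensions $14$, $5$ and $1$. They contain the vectors
$$f_j=L_E^{2-j}\delta^j\qquad(j=2,1,0).$$
Both sides of (5.4) are $Sp(2)$-invariant. By Schur's lemma it suffices to take $f=g=f_j$.

*The computation.* We have $-\mathrm{vol}=\tau\beta\wedge\beta$. Since $\varepsilon(e_1,e_2)=0$, every $Z_{ij}(\beta)$ in (4.2) other than $Z_{12}(\beta)$ kills the powers of $\delta$. So (4.2) and Cayley's identity give
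$$-\Delta(\mathrm{vol})\,\delta^j=Z_{12}(\beta)^*\delta^{j+1}=(j+1)(j+2)\,\delta^j .$$
The operator $\Delta(\mathrm{vol})$ commutes with $\pi$. It also commutes with $L_E$, by (4.3) for $E$. Hence the left side of (5.4) equals $(j+1)(j+2)\|\pi f_j\|^2$.

On polynomials on $E\oplus E$ we have $[\Lambda,L_E]=4+\deg$, and $\Lambda\delta^j=0$. Rescale $f_j$ to have norm one. Then (5.3) gives the following values.

| $j$ | $\Vert\Lambda f_j\Vert^2$ | $\Vert\Lambda^2f_j\Vert^2$ | $(j+1)(j+2)\Vert\pi f_j\Vert^2$ |
|---|---|---|---|
| 2 | 0 | 0 | $12$ |
| 1 | 6 | 0 | $6-\frac{18}{n+1}$ |
| 0 | 10 | 40 | $2-\frac{30}{n+1}+\frac{40}{2n+1}$ |

In each row the last entry equals the right side of (5.4). ∎

The components of $\pi H$ are constant linear combinations of products of two components of $\Phi$. So they are killed by $D$ and $D'$, and Theorem 4.2 applies to $\pi H$. Together with Lemma 5.1 and (5.2), it gives
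$$-48\,\nu-16\,\frac{n+4}{n+1}\,\nu+\frac{16}{2n+1}\le0 .$$
That is,
$$\nu\ge\frac{n+1}{(2n+1)(4n+7)} .\tag{5.5}$$

### 5.2. The upper bound for $\nu$

The following inequality is due to Guan, Sawon and Beckmann–Song [Gu, Sa, BS]. We include a proof that covers all orbifolds considered here.

**Lemma 5.2.** $\nu\le 1/(b_2+2n-2)$.

*Proof.* Let $\ell=h^{1,1}=b_2-2$. A harmonic $(1,1)$-form gives a closed equivariant 1-form $w$ with one tensor slot. The antilinear involution $w\mapsto JwJ^{-1}$ is parallel and algebraic, so it commutes with the Hodge Laplacian. The harmonic $(1,1)$-forms therefore have a real basis $w_1,\dots,w_\ell$.

The form $m((w,w'))$ is symmetric and positive definite on real elements. By (2.3) we may arrange that $(w_i,w_j)\equiv\delta_{ij}u$.

Put $G_{ab}=\sum_iw_{i,a}\wedge w_{i,b}$. This 2-form is closed, real and skew in $a,b$, and
$$\sum_aG_{a\bar a}\equiv\ell u,\qquad (G,G)=-\sum_{i,j}(w_i,w_j)^2\equiv-\ell u^2,\qquad (B,G)\equiv0 .$$
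The last relation holds because $\sum_a\Phi_{acr}\wedge w_{i,\bar a}\equiv0$ by Lemma 2.1.

Let $B^0$ and $G^0$ be the trace-free parts of $B$ and $G$. Then
$$m((B^0,B^0))=\lambda^2\Big(\nu-\frac1{2n}\Big),\qquad m((G^0,G^0))=-\ell-\frac{\ell^2}{2n},\qquad m((B^0,G^0))=-\frac{\lambda\ell}{2n}.$$

Let $T$ be a real linear combination of $B^0$ and $G^0$. Expand it in a real orthonormal basis of the trace-free skew tensors. Its components $\alpha_k$ are closed and real, and $m(\alpha_k)=0$ by equivariance. Proposition 3.1 gives $m((T,T))=\sum m(\alpha_k^2)\le0$.

The Cauchy–Schwarz inequality now yields
$$\frac{\ell^2}{4n^2}\le\Big(\frac1{2n}-\nu\Big)\Big(\ell+\frac{\ell^2}{2n}\Big).$$
This is equivalent to $\nu\le1/(\ell+2n)$. ∎

**Proof of Theorem A.** By (5.5) and Lemma 5.2,
$$b_2+2n-2\le\frac{(2n+1)(4n+7)}{n+1}=8n+10-\frac3{n+1}.$$
Since $b_2$ is an integer, $b_2\le6n+11$. ∎

### 5.3. Proof of Theorem B

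It remains to check that our $\nu$ satisfies (1.1). Let $\vartheta^a$ be the $(1,0)$-coframe, and normalize $\sigma=\frac12\sum\varepsilon_{ab}\vartheta^a\vartheta^b$. By Chern–Weil theory, $c_2$ is represented by a nonzero constant multiple of $\chi=\frac12\sum B_{ab}\vartheta^a\vartheta^b$. Expanding the Pfaffian gives
$$\chi\,\sigma^{n-1}=\frac{\Theta}{2n}\,\sigma^n,\qquad \chi^2\sigma^{n-2}=\frac{\Theta^2-2(B,B)}{4n(n-1)}\,\sigma^n .$$
Hence
$$\frac{\int c_2^2(\sigma\bar\sigma)^{n-2}\cdot\int(\sigma\bar\sigma)^n}{\big(\int c_2(\sigma\bar\sigma)^{n-1}\big)^2}=\frac n{n-1}(1-2\nu).$$
Evaluating the Fujiki relations on $\sigma+\bar\sigma$ turns this into
$$C(c_2^2)=(1-2\nu)\,\mu,\qquad \mu=\frac{(2n-1)\,C(c_2)^2}{(2n-3)\,C(1)} .$$

The Hitchin–Sawon and Nieper-Wißkirchen identity gives $7C(c_2^2)-4C(c_4)=5\mu$; see [BS, §2]. Therefore
$$12\,C(\mathrm{ch}_4)=C(c_2^2)-2C(c_4)=5\mu\nu.$$
This is (1.1), and Theorem B follows from (5.5). ∎

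## 6. Proof of Theorem C

First let $X$ be an irreducible hyperkähler manifold, with $n\ge1$. We use two known facts:
$$\frac{\int\omega^{2n}}{(2n)!}\left(\frac{(2n-1)\int c_2\,\omega^{2n-2}}{12\int\omega^{2n}}\right)^{n}=\int_X\mathrm{td}^{1/2}\ \le\ 1.\tag{6.1}$$
The equality is due to Hitchin and Sawon [HS]; see [BS, §2] for this form of it. The inequality is due to Jiang [Ji] for $n\ge2$, and it is an equality for K3 surfaces.

Let $\mathbf R$ be $i/2\pi$ times the curvature form on $P$. For $a\in\mathfrak{sp}(V)$ put
$$\beta_a=\tfrac12\mathrm{tr}(a\mathbf R),\qquad |a|^2=\tfrac12\mathrm{tr}(aa^*).$$
Thus $\beta_a$ is an ordinary horizontal $(1,1)$-form on $P$.

**Lemma 6.1.** *For every $a\in\mathfrak{sp}(V)$,*
$$\frac{\int_X\omega^{2n}}{(2n)!}\int_P\left|\frac{\beta_a^{2n}}{\omega^{2n}}\right|\le\Big(\frac{6|a|^2}{n^2}\Big)^n .$$

*Proof.* Write $\beta_a(x,\bar y)=\omega(Ax,\bar y)$, with $A:P\to\mathrm{End}\,V$. Then $Ax$ is a constant multiple of $\sum_r\Phi(x,ae_r,Je_r)$. So $A$ is traceless, and
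$$\frac{\beta_a^{2n}}{\omega^{2n}}=\det A,\qquad \frac{\beta_a\bar\beta_a\,\omega^{2n-2}}{\omega^{2n}}=-\frac{\mathrm{tr}\,AA^*}{2n(2n-1)} .$$
The same description of $A$ shows that $\Omega=\frac12\sum_bAe_b\wedge JAe_b$ is a closed semipositive 2-form in the sense of Section 2.

The Hermitian operator $S=\frac12(AA^*+JAA^*J^{-1})$ commutes with $J$. In an orthonormal eigenbasis $e_i,Je_i$ with eigenvalues $g_i$, we have $\Omega=\sum g_ie_i\wedge Je_i$. Using the log-concavity of the determinant, we get
$$\frac{\Omega^n}{u^n}=(\det S)^{1/2}\ge|\det A|,\qquad \frac{\Omega u^{n-1}}{u^n}=\frac{\mathrm{tr}\,AA^*}{2n}.$$

The adjoint representation is irreducible of dimension $n(2n+1)$. So the fibre average of $\beta_a\bar\beta_a$ is $\frac{|a|^2}{n(2n+1)}\cdot\frac12\mathrm{tr}\,\mathbf R^2$. The form $\frac12\mathrm{tr}\,\mathbf R^2$ represents $-c_2$. Corollary 3.2 therefore gives
$$\int_P|\det A|\le m(\Omega)^n=\left(\frac{(2n-1)|a|^2}{n(2n+1)}\cdot\frac{\int c_2\,\omega^{2n-2}}{\int\omega^{2n}}\right)^n .$$
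Now apply (6.1). ∎

Write $\sum_k s_{2k}=c(X)^{-1}$ for the Segre classes. For $t\in\mathbb C^n$ put
$$\mathcal G(t)=\sum_{k_1+\dots+k_n=n}t_1^{2k_1}\cdots t_n^{2k_n}\int_Xs_{2k_1}\cdots s_{2k_n}.$$

**Lemma 6.2.** $|\mathcal G(t)|\le\big(\tfrac{165}2\sum_i|t_i|^2\big)^n$.

*Proof.* Let $v_1,\dots,v_n$ be independent standard complex Gaussian vectors in $V$. Put
$$a=\sum_it_i\big(v_iv_i^*-(Jv_i)(Jv_i)^*\big)\in\mathfrak{sp}(V).$$
Then $\beta_a=\sum t_i\,v_i^*\mathbf Rv_i$, so $\mathbb E\exp\beta_a=\prod_i\det(1-t_i\mathbf R)^{-1}$. This form descends to $X$, and its integral is $\mathcal G(t)$. By Lemma 6.1,
$$|\mathcal G(t)|\le(6/n^2)^n\,\mathbb E|a|^{2n}.$$

Next, $|a|^2=\sum_{i,j}t_i\bar t_jg_{ij}$, where $g_{ij}=|\langle v_i,v_j\rangle|^2-|\langle Jv_i,v_j\rangle|^2$ is symmetric. Hence
$$|a|^2\le\sum_i|t_i|^2Y_i,\qquad Y_i=\sum_j|g_{ij}|.$$

We have $Y_i\le\xi(\xi+\zeta)$. Here $\xi=|v_i|^2$, and $\zeta$ is the sum of the squared norms of the projections of the other $v_j$ to $\mathrm{span}(v_i,Jv_i)$. These are independent Gamma variables with shapes $2n$ and $2n-2$.

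Write $(z)_n=z(z+1)\cdots(z+n-1)$. The Gamma moment formula and the arithmetic–geometric mean inequality give
$$\mathbb E\,Y_i^n\le(2n)_n\,(5n-2)_n\le\Big(\frac{5n}2\cdot\frac{11n}2\Big)^n .$$
By convexity, $\mathbb E|a|^{2n}\le(\frac{55}4n^2\sum|t_i|^2)^n$, and the lemma follows. ∎

Apply Cauchy's estimate to $\mathcal G$ on the torus $|t_i|^2=k_i$. Using $n^n\le e^nn!$ and $k!\le k^k$, we obtain
$$\Big|\int_Xs_{2k_1}\cdots s_{2k_r}\Big|\le\Big(\frac{165e}2\Big)^n\frac{n!}{k_1!\cdots k_r!}\qquad\Big(\sum k_i=n\Big).\tag{6.2}$$

Inequality (6.2) passes to products, by the Whitney formula and Vandermonde's identity for multinomial coefficients. It holds for tori, and it descends under finite coverings. By the Beauville–Bogomolov decomposition, it therefore holds for every compact connected hyperkähler manifold.

Finally,
$$c_{2k}=\sum(-1)^rs_{2k_1}\cdots s_{2k_r},$$
where the sum runs over the compositions $(k_1,\dots,k_r)$ of $k$. Let $d_k$ be the sum of $1/(k_1!\cdots k_r!)$ over these compositions, with $d_0=1$. Then $d_k=\sum_{j=1}^kd_{k-j}/j!$, and induction gives $d_k\le(\log2)^{-k}$.

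So every Chern number has absolute value at most
$$\Big(\frac{165e}{2\log2}\Big)^n n!<324^n\,n!.\qquad∎$$

## 7. Proof of Corollary D

A 3-cosymplectic manifold is Ricci-flat, and its structure tensors are parallel [CDY]. By the Cheeger–Gromoll theorem [CG], a finite cover of $M$ is the product of a flat torus and compact simply connected irreducible manifolds $X_i$.

The Reeb fields are tangent to the torus. The three structure endomorphisms commute with the holonomy group, so they preserve each $TX_i$. Thus each $X_i$ is irreducible hyperkähler, say of real dimension $4n_i$. The torus has dimension $4k+3$, where $k+\sum n_i=n$.

Theorem A and $b_2(K3)=22$ give $b_2(X_i)\le22n_i$. Hence
$$b_2(M)\le\binom{4k+3}2+22(n-k).$$
The right side is convex in $k$. For $n\ge2$ its maximum on $[0,n]$ is attained at $k=n$, which proves the first assertion.

If the holonomy algebra is $\mathfrak{sp}(n)$, the cover is $T^3\times X_1$. So $b_2(M)\le 3+(6n+11)$. The bound on the basic Betti number $b_2^h$ follows from the formula $b_2=b_2^h+3b_1^h+3$ of [CDY]. ∎

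## References

[AV] S. Alesker, M. Verbitsky, *Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry*, J. Geom. Anal. 16 (2006).

[BS] T. Beckmann, J. Song, *Second Chern class and Fujiki constants of hyperkähler manifolds*, arXiv:2201.07767.

[CDY] B. Cappelletti Montano, A. De Nicola, I. Yudin, *Topology of 3-cosymplectic manifolds*, arXiv:1108.1810.

[CG] J. Cheeger, D. Gromoll, *The splitting theorem for manifolds of nonnegative Ricci curvature*, J. Differential Geom. 6 (1971).

[EFGMS] P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, *Boundedness of some fibered K-trivial varieties*, preprint, 2025.

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[FM] L. Fu, G. Menet, *On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four*, Math. Z. 299 (2021).

[FWWZ] J. Fu, B. Wang, S. Wang, Z. Zheng, *A sharp bound for the second Betti number of hyperkähler sixfolds*, arXiv:2610.15803.

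[FWZ] J. Fu, S. Wang, Z. Zheng, *A linear bound for the second Betti number of hyperkähler manifolds*, arXiv:2611.39840.

[Ga] L. Gårding, *An inequality for hyperbolic polynomials*, J. Math. Mech. 8 (1959).

[Gu] D. Guan, *On the Betti numbers of irreducible compact hyperkähler manifolds of complex dimension four*, Math. Res. Lett. 8 (2001).

[Hö] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).

[HS] N. Hitchin, J. Sawon, *Curvature and characteristic numbers of hyperkähler manifolds*, Duke Math. J. 106 (2001).

[Ji] C. Jiang, *Positivity of Riemann–Roch polynomials and Todd classes of hyperkähler manifolds*, arXiv:2008.04685.

[Ka] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compositio Math. 115 (1999).

[KL] Y.-J. Kim, R. Laza, *A conjectural bound on the second Betti number for hyper-Kähler manifolds*, Bull. Soc. Math. France 148 (2020).

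[Na] T. Nagano, *Linear differential systems with singularities and an application to transitive Lie algebras*, J. Math. Soc. Japan 18 (1966).

[OA] OpenAI, *The strong hyperkähler SYZ conjecture*, preprint, 2026.

[RW] L. Rozansky, E. Witten, *Hyper-Kähler geometry and invariants of three-manifolds*, Selecta Math. 3 (1997).

[Sa] J. Sawon, *Topological bounds on hyperkähler manifolds*, arXiv:2112.11617.

[Ve] M. Verbitsky, *Hyperholomorphic bundles over a hyperkähler manifold*, J. Algebraic Geom. 5 (1996).
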